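\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,paralist}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}{Fact}[section]
\newtheorem{proposition}{Proposition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\tQ}{\widetilde{Q}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\tmu}{\widetilde{\mu}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\subhead}[1]{\medskip\noindent\emph{#1}}

\title{Grids vs Norms: Every Normed Plane Is a Weighted\\ Square Grid up to an Additive Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Burago and Ivanov constructed a graph, with bounded degree and edge lengths between two positive
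constants, whose metric is within an additive constant of the Euclidean plane. They asked which
Riemannian or Finsler manifolds have such a graph. Their graph is not planar, and their analysis
uses the smoothness of the circle.

We settle the question for all normed planes, with no assumption on smoothness or curvature. The
graph can be taken to be the square grid, and after a linear change of coordinates the constants
are the same for all norms. It follows that every centrally symmetric convex body in the plane is
the limit shape of a stationary ergodic first-passage percolation with uniformly bounded
fluctuations. The main tool is a discrepancy bound: every probability measure on an interval has a
sequence that integrates all convex $1$-Lipschitz functions with bounded total error over every run
of consecutive terms.
\end{abstract}

\section{Introduction}

The \emph{square grid} is the graph on $\Z^2$ in which each point is adjacent to its four nearest
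neighbors. A \emph{weighting} $w$ gives each edge a non-negative length, and $d_w$ denotes the
resulting shortest-path distance. For a norm $\|\cdot\|$ on $\R^2$, we say that $w$ has
\emph{additive error} at most $C$ if
\[
\bigl|\, d_w(u,v) - \|u-v\| \,\bigr| \le C \qquad \text{for all } u,v \in \Z^2 .
\]
Unit weights have error $0$ for the $\ell_1$-norm. A general norm has infinitely many extreme
directions, and the same edges must serve all of them at every distance scale.

A weighted graph is \emph{uniform} if its degrees are bounded and its edge lengths lie between two
positive constants. A metric space is \emph{approximable} if it is at finite Gromov--Hausdorff
distance from a uniform graph. Burago and Ivanov~\cite{BI15} asked which complete Riemannian or
Finsler manifolds are approximable. Normed planes are the most basic Finsler surfaces.

\head{Our Contributions.} We show that bounded error is possible for every norm on the plane. The
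unit circle may have any mixture of corners, flat pieces and singular curvature. Let $e_1,e_2$ be
the standard basis.

\begin{theorem}[Constant Additive Error for Every Norm]\label{thm:grid}
For every norm on $\R^2$, the square grid has a weighting with values in $[0,\|e_1\|+\|e_2\|]$ and
additive error at most $31(\|e_1\|+\|e_2\|)$.
\end{theorem}

For a suitable basis we can also keep the weights away from zero, with absolute constants.

\begin{theorem}[All Normed Planes Are Uniformly Approximable]\label{thm:uniform}
Every normed plane has a basis of unit vectors such that, in the coordinates of this basis, the
square grid has a weighting with values in $[\frac1{32},2]$ and additive error at most $126$. In
particular, every normed plane is approximable by a planar uniform graph.
\end{theorem}

In first-passage percolation, the weighting is random and $d_w$ is called the passage time.

\begin{corollary}[Every Shape with Bounded Fluctuations]\label{cor:fpp}
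For every norm on $\R^2$, there is a stationary ergodic random weighting of the square grid, with
bounded weights, whose additive error is almost surely at most $31(\|e_1\|+\|e_2\|)$.
\end{corollary}

\subhead{Research Background.}
Pach, Pollack and Spencer~\cite{PPS90} constructed graphs on $\Z^2$ that approximate large Euclidean
distances within a factor of $1+\epsilon$. The closest work to ours is that of Burago and
Ivanov~\cite{BI15}, who obtained constant additive error for the Euclidean norm with a non-planar
uniform graph. Cai et al.~\cite{CCD25} asked what can be achieved by non-negative weights on the
square grid itself. They proved error $O(D^{8/9})$ at Euclidean distance $D$, and listed constant
error as the strongest form of their question. That form is the Euclidean case of
Theorem~\ref{thm:grid}. Graphs with equal edge lengths were studied recently by Pach and
Tardos~\cite{PT26}, and by Benjamini~\cite{Ben26}, who proved a logarithmic lower bound for a class
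of planar graphs of this kind.

For arbitrary norms, H\"aggstr\"om and Meester~\cite{HM95} constructed stationary ergodic weightings
with error $o(D)$ in every dimension. Corollary~\ref{cor:fpp} improves the error to $O(1)$ in the
plane, for all pairs simultaneously. We make no claim about mixing for our model. We are not aware of
an earlier bounded-error result that covers all planar norms, even with non-planar graphs.

\head{Our Techniques.} We start from an idea of Burago and Ivanov~\cite{BI15}. The graph is cut into
layers, each of which can be crossed by two kinds of edges whose lengths have a constant sum. By
Legendre duality, distances are then governed by a sum with one term for each layer.

\subhead{Layers.} Suppose that between the diagonals $x+y=t$ and $x+y=t+1$, horizontal edges have
length $\|e_1\|+\beta_t$ and vertical edges have length $\|e_2\|-\beta_t$. A path going north-east
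should take its horizontal steps in the layers where $\beta_t$ is below some threshold $\lambda$. Its
length is then determined by $\sum_t|\beta_t-\lambda|$. The norm satisfies the same formula with the
sum replaced by an integral against a probability measure $\mu$, which records the slopes of the norm.

\subhead{Planarity.} Paths going south-east need a second family of layers, along the diagonals
$x-y=s$. We add the two perturbations on the same edges. Along a path that uses one family, the
other family telescopes. The symmetry of the norm gives just enough room for the weights to be
non-negative and for backward steps to be useless.

\subhead{Discrepancy.} It remains to choose the $\beta_t$ so that the sum and the integral differ by
$O(1)$, for every $\lambda$ and every run of consecutive layers. For the Euclidean norm, Burago and
Ivanov sample a smooth function along an irrational rotation. For a general norm, $\mu$ has no
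regularity at all. Nor can we ask for bounded discrepancy on all subintervals, which by Schmidt's
theorem~\cite{Sch72} already fails for the uniform measure.

\subhead{Routing Indices down a Tree.} We send each index $t$ down the tree of dyadic intervals, and
let $\beta_t$ be the limit point of its branch. Each node divides the indices that reach it between
its children in proportion to $\mu$. A single node can do this with discrepancy at most $1$, as in
the chairman assignment problem~\cite{Tij80}. However, level $k$ has $2^k$ nodes, and each can
contribute an error of $2^{-k}$. This gives a constant for each level, and there are infinitely many
levels.

\subhead{Sketch Analysis.} We make the errors of different nodes cancel. Away from $\lambda$, the
function $|z-\lambda|$ is affine. Hence, up to sign, the error of a node is its discrepancy times the
distance between the barycenters of its children. We put nearby nodes for which this distance is
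almost the same into a \emph{team}. One integral flow keeps the discrepancy of every node and every
team at most $1$. The error at level $k$ then drops to $O(2^{-k/3})$, which is summable.

\head{Future Direction.} Our results are confined to dimension two. The proof uses the fact that a
convex Lipschitz function of one variable is, up to scaling and an additive constant, an average of
the functions $|z-\lambda|$. Convex functions of several variables have no such representation. We do
not know whether every norm on $\R^d$ is approximable when $d\ge3$.

\section{Preliminaries}\label{sec:prelim}

We write $[T]:=\{1,\dots,T\}$ and $z^+:=\max\{z,0\}$. For a real interval $P$, its length is $|P|$.
A \emph{run} is a finite set $I$ of consecutive integers, and $|I|$ is its cardinality.

Let $\mu$ be a Borel probability measure on $\R$ with bounded support. A sequence $(z_t)_{t\in\Z}$ is
\emph{$C$-balanced} for $\mu$ if, for every run $I$ and every $\lambda\in\R$,
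\begin{equation}\label{eq:balanced}
\Bigl|\, \sum_{t\in I}|z_t-\lambda| \;-\; |I|\int|z-\lambda|\,d\mu(z) \,\Bigr| \le C .
\end{equation}
If $\mu$ has mean zero, then a sufficiently negative $\lambda$ gives $|\sum_{t\in I}z_t|\le C$.

A family of sets is \emph{laminar} if any two of its members are disjoint or nested. We use the
following standard consequence of flow integrality; for two chains, it is Knuth's two-way
rounding~\cite{Knu95}.

\begin{fact}[Rounding for Two Laminar Families]\label{fact:round}
Let $\mathcal L_1,\mathcal L_2$ be laminar families of subsets of $[T]$, and let $\alpha\in[0,1]^T$.
There are integers $\xi_t\in\{\lfloor\alpha_t\rfloor,\lceil\alpha_t\rceil\}$ such that
$|\sum_{t\in S}(\xi_t-\alpha_t)|\le1$ for all $S\in\mathcal L_1\cup\mathcal L_2$.
\end{fact}

\begin{proof}
Remove the empty set and add $[T]$ and all singletons to both families, so that each is a tree under
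inclusion. Direct the first tree away from its root and the second towards its root. Add an arc from
each leaf $\{t\}$ of the first tree to the same leaf of the second, and an arc from the second root
to the first. Each arc corresponds to a set $S$, and the values $\sum_{t\in S}\alpha_t$ form a
circulation. By flow integrality, there is an integral circulation that lies between the floor and
the ceiling of this value on every arc. Let $\xi_t$ be its value on the arc between the two leaves
$\{t\}$.
\end{proof}

\begin{fact}[John's Theorem~\cite{John48}]\label{fact:john}
Every normed plane has an inner product $\langle\cdot,\cdot\rangle$, with norm $|\cdot|$, such that
$|z|\le\|z\|$ for all $z$ and the following holds. There are finitely many vectors $u_i$ with
$|u_i|=\|u_i\|=1$, and numbers $\rho_i>0$ with $\sum_i\rho_i=2$, such that
$\sum_i\rho_i\langle u_i,z\rangle^2=|z|^2$ for all $z$.
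\end{fact}

\head{Slope Measures.} Fix a norm, and let $A:=\|e_1\|$ and $B:=\|e_2\|$. By choosing supporting
functionals at $e_1$ and $e_2$, we obtain numbers $a,b$ such that
\begin{equation}\label{eq:support}
\|(x,y)\|\ge Ax+by \quad\text{and}\quad \|(x,y)\|\ge ax+By \qquad\text{for all }(x,y)\in\R^2 .
\end{equation}
For $\theta\in[0,1]$, define
\[
g(\theta):=\|(\theta,1-\theta)\|-\theta A-(1-\theta)B .
\]
This function is convex and Lipschitz, and $g(0)=g(1)=0$. Let $Q:[0,1)\to\R$ be half of its right
derivative. Then $Q$ is non-decreasing, and
\begin{equation}\label{eq:Q}
\int_0^\theta Q \;=\; \tfrac12 g(\theta) \;=\; -\int_\theta^1 Q .
\end{equation}
The \emph{slope measure} $\mu$ is the law of $Q(U)$, where $U$ is uniform on $[0,1)$. It has mean zero.

The \emph{reflected norm} $(x,y)\mapsto\|(x,-y)\|$ has the same $A$ and $B$. Since $\|z\|=\|-z\|$, it
satisfies~\eqref{eq:support} with $-a,-b$ in place of $a,b$. Let $\tQ$ and $\tmu$ be the analogues of
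$Q$ and $\mu$ for the reflected norm. Finally, define
\[
P:=\Bigl[\frac{a-A}{2},\,\frac{B-b}{2}\Bigr], \qquad
\tP:=\Bigl[\frac{-a-A}{2},\,\frac{B+b}{2}\Bigr].
\]

\begin{proposition}[The Two Ranges Are Complementary]\label{prop:range}
The function $Q$ takes values in $P$, and $\tQ$ takes values in $\tP$. Moreover,
\[
\min P+\min\tP=-A, \qquad \max P+\max\tP=B, \qquad |P|+|\tP|=A+B .
\]
\end{proposition}

\begin{proof}
By~\eqref{eq:support}, we have $g(\theta)\ge(a-A)\theta$ and $g(\theta)\ge(b-B)(1-\theta)$. Since $g$
is convex and vanishes at $0$ and $1$, all its slopes lie in $[a-A,B-b]$. The same argument applies
to the reflected norm. The three identities follow from the definitions.
\end{proof}

\section{Routing Indices in Teams: Balanced Sequences for All Measures}\label{sec:balanced}

In this section, $\mu$ is an arbitrary measure and no norm is involved. Our goal is the following lemma.

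\begin{lemma}[Balanced Sequences Exist]\label{lem:balanced}
Let $\mu$ be a Borel probability measure on a compact interval $P$. Then some sequence with values in
$P$ is $31|P|$-balanced for $\mu$.
\end{lemma}

Up to an additive constant, every convex $1$-Lipschitz function on $P$ is an average of the functions
$|z-\lambda|$. Hence, the same bound holds for all such functions.

The case $|P|=0$ is trivial, so we rescale and assume $P=[0,1]$. We first fix $T$ and construct
$z_1,\dots,z_T$.

\head{Cells.} The \emph{cells} at level $k\ge0$ are the $2^k$ dyadic intervals of length $2^{-k}$
that partition $[0,1]$. They are half-open, except that the last one contains $1$. A cell $J$ has a
left child $J^0$ and a right child $J^1$. If $\mu(J)>0$, we write
$f_J:=\frac1{\mu(J)}\int_J f\,d\mu$ for the average of a function $f$ over $J$.

We say that $J$ \emph{branches} if both children have positive measure. In this case, its \emph{gap}
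$\Delta_J$ is the $\mu$-barycenter of $J^1$ minus that of $J^0$. Otherwise, we set $\Delta_J:=0$. At
level $k$ we have $0\le\Delta_J\le2^{-k}$.

\head{Blocks and Teams.} Fix a level $k$, and let $M:=2^{\lfloor k/3\rfloor}$. The \emph{blocks} are
the $M$ cells at level $\lfloor k/3\rfloor$, so each block contains $2^k/M$ cells at level $k$. For
each cell $J$ at level $k$, choose a \emph{class} $i(J)\in\{0,\dots,M-1\}$ such that
\begin{equation}\label{eq:class}
0\;\le\;\Delta_J-\frac{i(J)}{M}\,2^{-k}\;\le\;\frac{2^{-k}}{M}.
\end{equation}
A \emph{team} consists of all cells at level $k$ in a given block and of a given class. There are at
most $M^2$ teams.

\head{Routing.} For each $t\in[T]$, we construct cells $J_0(t)\supseteq J_1(t)\supseteq\cdots$ of
positive measure, where $J_k(t)$ is at level $k$. We start with $J_0(t):=[0,1]$. Given level $k$, let
\[
\alpha_t:=\frac{\mu(J^1)}{\mu(J)}, \qquad\text{where } J=J_k(t).
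\]
Let $\mathcal L_1$ consist of the sets $\{t\in[\tau]: J_k(t)=J\}$, over all cells $J$ at level $k$ and
all $\tau\in[T]$. Let $\mathcal L_2$ consist of the sets $\{t\in[\tau]: J_k(t)\in\mathcal G\}$, over
all teams $\mathcal G$ and all $\tau\in[T]$. Each family is a union of chains on disjoint ground sets,
and so is laminar.

Take $\xi$ from Fact~\ref{fact:round}. Let $J_{k+1}(t)$ be the right child of $J_k(t)$ if $\xi_t=1$,
and the left child otherwise. This child has positive measure, because $\xi_t=\alpha_t$ whenever
$\alpha_t\in\{0,1\}$. Finally, let $z_t$ be the common point of the closures of the cells $J_k(t)$.

\begin{lemma}[Small Error at Each Level]\label{lem:level}
Let $f(z):=|z-\lambda|$ with $\lambda\in[0,1]$. For every level $k$ and every $\tau\in[T]$,
\[
\Bigl|\sum_{t=1}^{\tau}\bigl(f_{J_{k+1}(t)}-f_{J_k(t)}\bigr)\Bigr| \;\le\; \frac2M+\frac{M^2}{2^k},
\qquad\text{where } M=2^{\lfloor k/3\rfloor}.
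\]
\end{lemma}

\begin{proof}
For a cell $J$ at level $k$, let $c_J:=f_{J^1}-f_{J^0}$ if $J$ branches, and let $c_J:=0$ otherwise.
Since $f$ is $1$-Lipschitz, $|c_J|\le2^{-k}$. If $J=J_k(t)$ branches, then $f_J=f_{J^0}+\alpha_tc_J$
and $f_{J_{k+1}(t)}=f_{J^0}+\xi_tc_J$. Hence,
\[
f_{J_{k+1}(t)}-f_{J_k(t)}=(\xi_t-\alpha_t)\,c_J .
\]
This also holds if $J$ does not branch, because both sides are then zero. Therefore, the sum to be
bounded is $\sum_Jc_JD_J$, where
\[
D_J:=\sum_{t\in[\tau]:\,J_k(t)=J}(\xi_t-\alpha_t).
\]
By the choice of $\xi$, we have $|D_J|\le1$ for every cell, and $|\sum_{J\in\mathcal G}D_J|\le1$ for
every team.

The block containing $\lambda$ has $2^k/M$ cells, so it contributes at most $1/M$ in absolute value.

On any other block, $f$ is affine with slope $\sigma\in\{-1,1\}$, and hence $c_J=\sigma\Delta_J$ for
all cells in the block. Let $\mathcal G$ be a team of class $i$ in such a block. By~\eqref{eq:class},
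\[
\Bigl|\sum_{J\in\mathcal G}c_JD_J\Bigr|
\;\le\;\frac{i}{M}\,2^{-k}\Bigl|\sum_{J\in\mathcal G}D_J\Bigr|+\frac{2^{-k}}{M}\sum_{J\in\mathcal G}|D_J|
\;\le\;2^{-k}+\frac{|\mathcal G|\,2^{-k}}{M}.
\]
There are at most $M^2$ teams, and together they have $2^k$ cells. Hence, these blocks contribute at
most $M^22^{-k}+1/M$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:balanced}]
Let $f(z):=|z-\lambda|$. We may assume $\lambda\in[0,1]$, because moving $\lambda$ to the nearest point
of $[0,1]$ changes $f$ on $[0,1]$ only by an additive constant. We have $f_{J_0(t)}=\int f\,d\mu$ and
$|f_{J_k(t)}-f(z_t)|\le2^{-k}$. We sum Lemma~\ref{lem:level} over all $k$, taking the levels
$3j,3j+1,3j+2$ together. For every $\tau\in[T]$, this gives
\[
\Bigl|\sum_{t=1}^{\tau}f(z_t)-\tau\int f\,d\mu\Bigr|
\;\le\;\sum_{j\ge0}\Bigl(6+1+\frac12+\frac14\Bigr)2^{-j}\;=\;\frac{31}{2}.
\]
A run in $[T]$ is the difference of two prefixes, so it satisfies~\eqref{eq:balanced} with $C=31$.

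By shifting indices, for every $N$ we obtain such a sequence on $\{-N,\dots,N\}$. By a diagonal
argument, some subsequence of these sequences converges at every $t\in\Z$. For fixed $I$ and
$\lambda$, condition~\eqref{eq:balanced} is closed and involves finitely many terms. Hence, the limit
is $31$-balanced.
\end{proof}

\section{Achieving Constant Error on the Square Grid}\label{sec:grid}

We return to the notation of Section~\ref{sec:prelim}. Let $(\beta_t)_{t\in\Z}$ be a sequence in $P$,
and let $(\gamma_s)_{s\in\Z}$ be a sequence in $\tP$.

\head{The Weighting.} For each edge of the grid there are unique integers $t,s$ such that, at its two
endpoints, $x+y$ takes the values $t$ and $t+1$, and $x-y$ takes the values $s$ and $s+1$. We call
$(t,s)$ the \emph{indices} of the edge, and we define
\begin{equation}\label{eq:w}
w(e):=\begin{cases}
A+\beta_t+\gamma_s & \text{if $e$ is horizontal},\\
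B-\beta_t-\gamma_s & \text{if $e$ is vertical}.
\end{cases}
\end{equation}
By Proposition~\ref{prop:range}, we have $-A\le\beta_t+\gamma_s\le B$. Hence, all weights lie in
$[0,A+B]$. This section proves the following lemma.

\begin{lemma}[Balanced Sequences Give Small Error]\label{lem:error}
If $\beta$ is $C$-balanced for $\mu$ and $\gamma$ is $\tC$-balanced for $\tmu$, then $w$ has additive
error at most $C+\tC$.
\end{lemma}

\head{Potentials.} For $\lambda\in P$, choose functions $S_\lambda,\Gamma:\Z\to\R$ with
$S_\lambda(t+1)-S_\lambda(t)=|\beta_t-\lambda|$ and $\Gamma(s+1)-\Gamma(s)=\gamma_s$. Define
\[
\varphi_\lambda(x,y):=(A+\lambda)x+(B-\lambda)y-S_\lambda(x+y)+\Gamma(x-y).
\]

\begin{lemma}[Potentials Are Lipschitz]\label{lem:potential}
Let $\lambda\in P$, and let $e$ be an edge with indices $(t,s)$. Let $\delta$ be the increment of
$\varphi_\lambda$ when $e$ is traversed eastwards or northwards. Then $|\delta|\le w(e)$. Moreover,
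$\delta=w(e)$ if $e$ is horizontal and $\beta_t\le\lambda$, or if $e$ is vertical and
$\beta_t\ge\lambda$.
\end{lemma}

\begin{proof}
A step east increases both $x+y$ and $x-y$. Hence, for a horizontal edge,
\[
\delta=A+\lambda-|\beta_t-\lambda|+\gamma_s=w(e)-2(\beta_t-\lambda)^+ .
\]
By Proposition~\ref{prop:range}, $w(e)-(\beta_t-\lambda)=A+\lambda+\gamma_s\ge0$. Since also
$w(e)\ge0$, we get $0\le(\beta_t-\lambda)^+\le w(e)$, which proves both claims in this case.

A step north increases $x+y$ and decreases $x-y$. Hence, for a vertical edge,
\[
\delta=B-\lambda-|\beta_t-\lambda|-\gamma_s=w(e)-2(\lambda-\beta_t)^+ .
\]
Here $w(e)-(\lambda-\beta_t)=B-\lambda-\gamma_s\ge0$, and we conclude in the same way.
\end{proof}

\begin{lemma}[Exact Formula for Distances]\label{lem:distance}
Let $u=(x,y)\in\Z^2$ and $v=u+(m,n)$, where $m,n\ge0$ are integers. Let $I$ be the run of $m+n$
integers starting at $x+y$. Then,
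\[
d_w(u,v)=\Gamma(x-y+m-n)-\Gamma(x-y)
+\max_{\lambda\in P}\Bigl\{(A+\lambda)m+(B-\lambda)n-\sum_{t\in I}|\beta_t-\lambda|\Bigr\}.
\]
\end{lemma}

\begin{proof}
The right-hand side equals $\max_{\lambda\in P}(\varphi_\lambda(v)-\varphi_\lambda(u))$. By
Lemma~\ref{lem:potential}, this is a lower bound on the length of every path from $u$ to $v$, whether
monotone or not.

For the other direction, let $I_0\subseteq I$ consist of $m$ indices with the smallest values of
$\beta_t$. Choose $\lambda\in P$ such that $\beta_t\le\lambda$ on $I_0$ and $\beta_t\ge\lambda$ on
$I\setminus I_0$. Start at $u$ and go through $t\in I$ in increasing order, stepping east if
$t\in I_0$ and north otherwise. This path ends at $v$, and the edge used for $t$ has first index $t$.
By Lemma~\ref{lem:potential}, its length is exactly $\varphi_\lambda(v)-\varphi_\lambda(u)$.
\end{proof}

\begin{lemma}[Matching Formula for the Norm]\label{lem:norm}
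For all $m,n\ge0$,
\[
\|(m,n)\|=\max_{\lambda\in P}\Bigl\{(A+\lambda)m+(B-\lambda)n-(m+n)\int|z-\lambda|\,d\mu(z)\Bigr\}.
\]
\end{lemma}

\begin{proof}
By homogeneity, we may assume $(m,n)=(\theta,1-\theta)$ with $\theta\in[0,1]$. By~\eqref{eq:Q},
\[
\int|z-\lambda|\,d\mu(z)=\int_0^1|Q-\lambda|
\;\ge\;\int_0^\theta(\lambda-Q)+\int_\theta^1(Q-\lambda)=(2\theta-1)\lambda-g(\theta).
\]
Hence, the expression in braces is at most $\theta A+(1-\theta)B+g(\theta)=\|(\theta,1-\theta)\|$.
Since $Q$ is non-decreasing with values in $P$, equality holds for $\lambda=Q(\theta)$ if $\theta<1$,
and for $\lambda=\max P$ if $\theta=1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:error}]
Let $v-u=(m,n)$. By exchanging $u$ and $v$, we may assume $m\ge0$.

Suppose first that $n\ge0$. Since $\beta$ is $C$-balanced, the expressions in braces in
Lemmas~\ref{lem:distance} and~\ref{lem:norm} differ by at most $C$ for every $\lambda$, and so do their
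maxima. Up to sign, the remaining term $\Gamma(x-y+m-n)-\Gamma(x-y)$ is the sum of $\gamma$ over a run.
Since $\tmu$ has mean zero, this term is at most $\tC$ in absolute value.

Now suppose $n<0$. The reflection $(x,y)\mapsto(x,-y)$ keeps horizontal edges horizontal and vertical
edges vertical, and it exchanges the two indices of every edge. Hence, it turns $w$ into the
weighting~\eqref{eq:w} for the reflected norm, with $(\beta,\mu,P)$ and $(\gamma,\tmu,\tP)$ exchanged.
The first case applies to that weighting.
\end{proof}

\section{Achieving Positive Weights via Parity Classes}\label{sec:positive}

The weights in~\eqref{eq:w} can be arbitrarily close to zero. This happens only when $\beta_t$ and
$\gamma_s$ are both near the bottom of their ranges, or both near the top. We prevent it by using
different parts of the measures at even and odd indices. Define the \emph{margin}
\[
c:=\frac12\,\min_{\sigma\in\{-1,1\}}\ \min\bigl\{\,\|(\sigma,3)\|-(\sigma a+3B),\ \
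\|(3,\sigma)\|-(3A+\sigma b)\,\bigr\}.
\]
By~\eqref{eq:support}, we have $c\ge0$. If the norm is strictly convex, then each inequality
in~\eqref{eq:support} is tight on a single ray only, and so $c>0$.

\begin{lemma}[Weights above the Margin]\label{lem:positive}
The square grid has a weighting with values in $[c,A+B]$ and additive error at most $63(A+B)$.
\end{lemma}

The proof uses the next two lemmas.

\begin{lemma}[Middle Slopes Avoid the Endpoints]\label{lem:middle}
For $\frac14\le\theta\le\frac34$, we have $\min P+c\le Q(\theta)\le\max P-c$ and
$\min\tP+c\le\tQ(\theta)\le\max\tP-c$.
\end{lemma}

\begin{proof}
Since $Q$ is non-decreasing, $Q(\theta)$ lies between the averages of $Q$ over $[0,\frac14]$ and over
$[\frac34,1)$. By~\eqref{eq:Q}, these averages are $2g(\frac14)$ and $-2g(\frac34)$. Moreover,
\[
2g(\tfrac14)-\min P=\tfrac12\bigl(\|(1,3)\|-a-3B\bigr)\ge c, \qquad
\max P+2g(\tfrac34)=\tfrac12\bigl(\|(3,1)\|-3A-b\bigr)\ge c .
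\]
For the reflected norm, the same computation gives the two terms with $\sigma=-1$.
\end{proof}

\begin{lemma}[Interleaving]\label{lem:interleave}
Let $\nu_0,\nu_1$ be probability measures on an interval of length $\ell$. For $r\in\{0,1\}$, suppose
that $(z_{2j+r})_{j\in\Z}$ is $31\ell$-balanced for $\nu_r$. Then $(z_t)_{t\in\Z}$ is
$63\ell$-balanced for $\nu:=\frac12(\nu_0+\nu_1)$.
\end{lemma}

\begin{proof}
Let $f(z):=|z-\lambda|$, and suppose that a run $I$ has $n_0$ even and $n_1$ odd elements. Then
$\sum_{t\in I}f(z_t)$ is within $62\ell$ of
\[
n_0\int f\,d\nu_0+n_1\int f\,d\nu_1
=|I|\int f\,d\nu+\frac{n_0-n_1}{2}\Bigl(\int f\,d\nu_0-\int f\,d\nu_1\Bigr).
\]
Since $|n_0-n_1|\le1$ and $f$ is $1$-Lipschitz, the last term is at most $\ell/2$ in absolute value.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:positive}]
Let $U$ be uniform on $[0,1)$. Let $\mu_1$ be the law of $Q(U)$ given $U\in[\frac14,\frac34]$, and let
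$\mu_0$ be its law given the complementary event. Let $\tmu_0$ be the law of $\tQ(U)$ given
$U\ge\frac12$, and let $\tmu_1$ be its law given $U<\frac12$. Then $\mu=\frac12(\mu_0+\mu_1)$ and
$\tmu=\frac12(\tmu_0+\tmu_1)$. By Lemma~\ref{lem:middle} and monotonicity, these four measures are
supported on the intervals listed below. We apply Lemma~\ref{lem:balanced} four times, to obtain
\begin{compactitem}
\item the even terms of $\beta$ from $\mu_0$, with values in $P$;
\item the odd terms of $\beta$ from $\mu_1$, with values in $[\min P+c,\ \max P-c]$;
\item the even terms of $\gamma$ from $\tmu_0$, with values in $[\min\tP+c,\ \max\tP]$;
\item the odd terms of $\gamma$ from $\tmu_1$, with values in $[\min\tP,\ \max\tP-c]$.
\end{compactitem}
By Lemmas~\ref{lem:interleave} and~\ref{lem:error}, the weighting~\eqref{eq:w} has additive error at
most $63(|P|+|\tP|)=63(A+B)$.

The horizontal edge from $(x,y)$ to $(x+1,y)$ has indices $(t,s)=(x+y,x-y)$, which have the same
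parity. If both are odd, then $\beta_t\ge\min P+c$; if both are even, then $\gamma_s\ge\min\tP+c$. In
either case, Proposition~\ref{prop:range} gives $\beta_t+\gamma_s\ge-A+c$.

The vertical edge from $(x,y)$ to $(x,y+1)$ has indices $(t,s)=(x+y,x-y-1)$, one of which is odd. If
$t$ is odd, then $\beta_t\le\max P-c$; if $s$ is odd, then $\gamma_s\le\max\tP-c$. In either case,
$\beta_t+\gamma_s\le B-c$. Hence, every weight is at least $c$.
\end{proof}

\section{Uniform and Stationary Grids for Every Normed Plane}\label{sec:final}

We now derive the three results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
Apply Lemma~\ref{lem:balanced} to $\mu$ on $P$ and to $\tmu$ on $\tP$, and use the two sequences
in~\eqref{eq:w}. The weights lie in $[0,A+B]$. By Lemma~\ref{lem:error} and
Proposition~\ref{prop:range}, the additive error is at most $31(|P|+|\tP|)=31(A+B)$.
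\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Take the inner product and the vectors $u_i$ from Fact~\ref{fact:john}, and let $f_1:=u_1$. Since
$\sum_i\rho_i\langle u_i,f_1\rangle^2=1$ and $\sum_i\rho_i=2$, some $u_i$ satisfies
$\langle u_i,f_1\rangle^2\le\frac12$. Call this vector $f_2$, and let $\kappa:=\langle f_1,f_2\rangle$.
Then $f_1,f_2$ form a basis, and in its coordinates $A=B=1$. Since
$\|z\|\ge|z|\ge\langle f_j,z\rangle$ for $j=1,2$, the inequalities~\eqref{eq:support} hold with
$a=b=\kappa$.

Next we bound the margin. For $\sigma\in\{-1,1\}$, we have
$|\sigma f_1+3f_2|^2=(3+\sigma\kappa)^2+1-\kappa^2$. Hence,
\[
\|\sigma f_1+3f_2\|-(3+\sigma\kappa)
\;\ge\;\frac{1-\kappa^2}{|\sigma f_1+3f_2|+3+\sigma\kappa}
\;\ge\;\frac{1/2}{8}=\frac1{16}.
\]
The same holds with $f_1$ and $f_2$ exchanged, so $c\ge\frac1{32}$. Lemma~\ref{lem:positive} now gives
weights in $[\frac1{32},2]$ and additive error at most $126$.

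Finally, every point of the normed plane is within distance $1$ of the lattice $\Z f_1+\Z f_2$, and
every point on an edge of the weighted grid is within distance $1$ of a vertex. Hence, the
Gromov--Hausdorff distance between the two spaces is bounded by an absolute constant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fpp}]
Let $\Omega$ be the set of pairs $(\beta,\gamma)\in P^{\Z}\times\tP^{\Z}$ such that $\beta$ is
$31|P|$-balanced for $\mu$ and $\gamma$ is $31|\tP|$-balanced for $\tmu$. This set is compact in the
product topology, and it is non-empty by Lemma~\ref{lem:balanced}. Let $(x,y)\in\Z^2$ act on $\Omega$
by shifting $\beta$ by $x+y$ and $\gamma$ by $x-y$. Under~\eqref{eq:w}, this corresponds to
translating the weighting by $(x,y)$.

A continuous action of $\Z^2$ on a non-empty compact metrizable space has an ergodic invariant
probability measure. The image of this measure under~\eqref{eq:w} is stationary and ergodic. By
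Lemma~\ref{lem:error}, every weighting obtained from $\Omega$ has additive error at most $31(A+B)$.
\end{proof}

\end{document}
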